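# When do Néron models exist? Normal bases and arbitrary valuation rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give necessary and sufficient conditions for the existence of Néron models beyond Dedekind bases. Over an excellent normal ℚ-scheme, a semi-abelian variety has a Néron model if and only if its reflexive Hodge sheaf is locally free. In particular, Néron models always exist over regular surfaces in characteristic zero. In arbitrary characteristic, a Néron model exists as a Deligne–Mumford stack if and only if the formal group extends. Semi-abelian reduction implies existence over every normal integral scheme. Finally, we determine exactly which smooth connected commutative groups have Néron models over an arbitrary valuation ring.

## 1. Introduction

Let $S$ be a normal integral scheme with function field $K$, and let $G$ be a smooth connected commutative $K$-group. A **Néron model** of $G$ is a smooth algebraic space $N\to S$, with $N_K=G$, such that
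$$N(T)\longrightarrow G(T_K)$$
is bijective for every smooth $S$-scheme $T$. As in [HMOP] and [Kim], we require neither separatedness nor quasi-compactness. Those papers start from an abelian scheme over a regular dense open subset. The resulting notion is the same, because rational sections of abelian schemes over regular schemes extend.

A **Néron stack** is defined in the same way, with "Deligne–Mumford stack" and "equivalence" in place of "algebraic space" and "bijective". Both objects are unique and commute with localization on $S$.

### Previous results

Over a discrete valuation ring, the work of Néron and Raynaud gives a complete answer: a Néron model exists if and only if $G$ contains no $\mathbb G_a$ over the completion of $K$ [BLR, 10.2/2].

Over higher-dimensional bases, Holmes [Ho] showed that separated Néron models rarely exist. Without separatedness, the strongest existence theorems I know concern two special classes.

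* Holmes, Molcho, Orecchia and Poiret [HMOP] treat Jacobians of prestable curves over log regular bases, smooth away from the boundary.
* Kim [Kim] treats projective Lagrangian fibrations over smooth bases, assuming that no fibre is everywhere non-reduced.

Over non-discrete valuation rings there are two recent results.

* Cornut [Co] constructs a model of $\mathbb G_m$ over any scheme, and proves the Néron property over Prüfer schemes.
* Kaib and Werner [KW] prove existence for semi-abelian varieties with semi-abelian reduction, over henselian valuation rings whose non-generic residue fields are all algebraically closed. They describe this as a partial answer to the general existence problem. They also prove a pointed mapping property for semi-abelian schemes over normal bases.

### New results

Let $S$ be noetherian and let $G$ be semi-abelian of dimension $g$. At each codimension one point $\mathfrak p$ there is a classical Néron model $N_\mathfrak p$. Its invariant differentials form a lattice $\omega_\mathfrak p$ in those of $G$. These lattices are the stalks of a unique reflexive coherent sheaf $\omega$ on $S$, the **Hodge sheaf**.

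Let $\Lambda_\mathfrak p\subset\widehat{\mathcal O}_{G,0}$ be the ring of the formal completion of $N_\mathfrak p$ along its zero section. We say that **the formal group extends** if the following holds.

> **(F)** Zariski locally on $S$, there are $t_1,\dots,t_g\in\widehat{\mathcal O}_{G,0}$, vanishing at $0$, such that $\Lambda_\mathfrak p=\mathcal O_{S,\mathfrak p}[[t_1,\dots,t_g]]$ for all $\mathfrak p$.

**Theorem A.** *Let $S$ be an excellent noetherian normal integral scheme, and let $G$ be a semi-abelian variety over $K$.*

1. *$G$ has a Néron stack if and only if (F) holds. Its stabilizers are finite $p$-groups in residue characteristic $p>0$, and are trivial in residue characteristic $0$.*
2. *If $S$ is a $\mathbb Q$-scheme, then $G$ has a Néron model if and only if $\omega$ is locally free.*

There is no assumption on the degeneration locus or on the type of reduction. Nontrivial stabilizers do occur (Example 5.1).

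**Corollary B.** *Let $S$ be a $\mathbb Q$-scheme as in Theorem A.*

1. *If $S$ is regular of dimension at most $2$, every semi-abelian variety over $K$ has a Néron model. Conversely, if $S$ is a complex variety and every abelian variety over $K$ has a Néron model, then $S$ is smooth of dimension at most $2$.*
2. *If $S$ is regular, every abelian scheme over the complement of a normal crossings divisor has a Néron model.*
3. *Let $X\to S$ be any projective Lagrangian fibration of a smooth complex symplectic variety, with $S$ smooth. Then $\operatorname{Pic}^0(X_K)$ and $\operatorname{Aut}^0(X_K)$ have Néron models.*

Part 3 removes Kim's hypothesis on the fibres for these two abelian varieties.

**Theorem C.** *Let $H$ be a semi-abelian scheme over any normal integral scheme. Then $H_K$ has a Néron model, and it contains $H$ as an open subgroup.*

No noetherian hypothesis is needed. This contains the existence statements for Néron models quoted above from [HMOP], [Co] and [KW], as statements about algebraic spaces.

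Now let $O$ be a valuation ring that is not a field, with maximal ideal $\mathfrak m$. Put $\mathfrak p=\bigcap_n\mathfrak m^n$, and let $\kappa$ be the residue field of $O_\mathfrak p$. There are two cases.

* **(I)** $\mathfrak m=\mathfrak m^2$. Then $\mathfrak p=\mathfrak m$, and we put $\widehat\kappa=\kappa$.
* **(II)** $\mathfrak m=(\pi)$. Then $O_\mathfrak p=O[1/\pi]$, and $D=O/\mathfrak p$ is a discrete valuation ring with fraction field $\kappa$. We write $\widehat\kappa$ for the completion.

**Theorem D.** *A smooth connected commutative group $G$ over $\operatorname{Frac}O$ has a Néron model over $O$ if and only if it extends to a smooth, separated, finitely presented $O_\mathfrak p$-group scheme $H$ with connected fibres such that $H_{\widehat\kappa}$ contains no $\mathbb G_a$. The Néron model is then separated, and its identity component is a scheme.*

*If $\kappa$ is perfect, the condition says exactly that $G$ has semi-abelian reduction over $O_\mathfrak p$.*

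For a discrete valuation ring we have $\mathfrak p=0$, and this is the classical criterion. Over the integers of a perfectoid field, an abelian variety has a Néron model only if it has semi-abelian reduction. Over $\mathbb Z_p+t\mathbb Q_p[[t]]$, it has one exactly when it has semi-abelian reduction over $\mathbb Q_p[[t]]$, with no further condition at $p$.

## 2. Preliminaries

We use the following results.

* **Weil** [BLR, 4.4/1]. Over a normal noetherian base, consider a map from a fibrewise dense open subset of a smooth scheme to a smooth separated group scheme. If it is defined in codimension at most one, it extends everywhere.
* **Popescu** [St, Tag 07GC]. A regular homomorphism of noetherian rings is a filtered colimit of smooth ones. This applies to a smooth map of excellent rings followed by completion along an ideal.
* **Raynaud–Gruson** [RG, I.3.3.1, I.3.4.7]. A smooth algebra with geometrically integral fibres is a projective module. A flat algebra of finite type over a domain is finitely presented.

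We identify a sheaf on the small étale site of a scheme with the étale algebraic space representing it.

A **pointed family** $(T,\tau)$ is a smooth finitely presented morphism with geometrically connected fibres, together with a section $\tau$. Every smooth morphism $W\to V$ is, étale locally on $W$, a pointed family over an étale $V$-scheme. To see this, choose an étale local section meeting a given component of a geometric fibre. The union of the fibre components meeting that section is open [EGA IV, 15.6.5].

**Lemma 2.1.** *Let $T$ be a pointed family over a normal domain $R$ with fraction field $K$. Let $H$ be a smooth separated finitely presented $R$-group scheme. If $y:T_K\to H_K$ extends over an open subset meeting every fibre, then it extends over $T$.*

*Proof.* The map is defined on a quasi-compact open subset that meets every fibre and contains $T[1/h]$ for some $h\ne0$. All these data descend to a finitely generated normal subring of $R$. There the open subset is fibrewise dense and contains the generic fibre, so it contains every point of codimension one. Apply Weil's theorem. ∎

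Call a smooth connected commutative group over a field **wound** if it contains no $\mathbb G_a$. For unipotent groups, this is insensitive to separable extensions and is equivalent to the absence of nonconstant maps from $\mathbb A^1$ [CGP, B.3.2].

Both facts carry over to our setting, for separable algebraic extensions. Indeed, the largest smooth connected unipotent subgroup over a separable closure descends. Also, the image of a map from $\mathbb A^n$ sending $0$ to $0$ generates a smooth connected unipotent subgroup. Restricting to lines shows that every map from $\mathbb A^n$ to a wound group is constant.

## 3. Rigidity and the proof of Theorem C

The next proof is an algebraic analogue of Brody's rescaling argument.

**Proposition 3.1.** *Let $O$ be a valuation ring with fraction field $K$. Let $H$ be a smooth separated finitely presented commutative $O$-group scheme with connected fibres and wound closed fibre.*

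1. *For every pointed family $(T,\tau)$ over $O$, every $y:T_K\to H_K$ with $y\tau=0$ extends to $T\to H$.*
2. *Every fibre of $H$ is wound.*

*Proof.* We may assume $O\ne K$.

(1) Successively adjoin $\ell$-th roots, for primes $\ell$, of elements whose values are not divisible by $\ell$. This gives an extension of $O$ with divisible value group and the same residue field. Extensions of $y$ are unique by flatness and separatedness, so they descend. We may therefore assume that the value group $\Gamma$ is divisible. Write $v$ for the valuation.

By Lemma 2.1 we may shrink $T$ around $\tau$. So assume that $T$ is affine, with an étale map $s:T\to\mathbb A^n$ such that $s^{-1}(0)=\tau$. For $0\ne c\in O$, let $T_c$ be the pullback of $T$ by $s=cs'$. It is a pointed family with generic fibre $T_K$. Its fibre at any prime containing $c$ is affine $n$-space. Let $\zeta_c$ be the generic point of its closed fibre.

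Expand $f\in\mathcal O(T)$ along $\tau$ as $\sum a_Is^I$, and put
$$w_r(f)=\min_I\,\bigl(v(a_I)+r|I|\bigr),\qquad r=v(c)\ge0 .$$
The $O$-module $\mathcal O(T_c)$ is projective, hence free. So a nonzero $f$ can be written $af'$, with $a\in O$ and $f'$ nonzero on the closed fibre of $T_c$. That fibre is integral, so the expansion of $f'$ in $s'$ has a unit coefficient. Thus the minimum exists and equals $v(a)$.

It follows that $w_r$ is a valuation of $K(T)$ whose ring is $\mathcal O_{T_c,\zeta_c}$. Since the minimum is attained for $r=0$, finitely many indices $I$ compute it for all $r\geq 0$. So for every nonzero rational function $f$, the function $r\mapsto w_r(f)$ is continuous and piecewise affine, with finitely many pieces and integer slopes.

Choose an affine neighbourhood of the zero section of $H$, and generators $f_i$ of its coordinate ring that vanish on that section. We may assume $y\neq0$. Put
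$$\mu(r)=\min_i w_r(y^*f_i).$$
We can write $y^*f_i=a_i/b_i$ with $a_i,b_i\in\mathcal O(T)$, $a_i(\tau)=0$ and $b_i(\tau)\ne0$. Then $w_r(y^*f_i)\ge r-v(b_i(\tau))$. So $\mu(r)\ge0$ for large $r$, and there is a least $r_0\ge0$ with $\mu(r_0)\ge0$.

Choose $c$ with $v(c)=r_0$. Then $y$ is defined at $\zeta_c$, so it extends to $T_c$ by Lemma 2.1. Suppose $r_0>0$. The closed fibre of $T_c$ is then an affine space, so it maps to $0$. This gives $\mu(r_0)>0$, contradicting minimality by continuity. Hence $r_0=0$ and $T_c=T$.

(2) Passing to a quotient of $O$, it suffices to treat the generic fibre. Suppose $\iota:\mathbb G_a\hookrightarrow H_K$. By (1), the map $s\mapsto\iota(cs)$ extends to $\mathbb A^1_O$ for every $c\in K$. Differentiating puts a $K$-line inside the finite free module $\operatorname{Lie}H$, which is impossible. ∎

**Proposition 3.2.** *Let $S$ be normal and integral, and let $H$ be a smooth commutative $S$-group algebraic space with $H_K=G$. Assume:*

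* *(a) $H(T)\to G(T_K)$ is injective for every smooth $T$;*
* *(b) for every pointed family $(T,\tau)$ over an étale $S$-scheme, each $y\in G(T_K)$ with $y\tau=0$ lies in $H(T)$.*

*Then $G$ has a Néron model containing $H$ as an open subgroup.*

*Proof.* Let $E_0\subset E$ be the étale $S$-groups representing the sheaves $S'\mapsto H(S')$ and $S'\mapsto G(S'_K)$ on the small étale site. There is a tautological homomorphism $E_0\to H$. Put
$$N=(H\times_SE)/E_0,$$
for the antidiagonal action. This action is free and $E_0$ is étale, so $N$ is a smooth algebraic space containing $H$ as an open subgroup. Since $E_{0,K}=E_K$, we have $N_K=G$.

It suffices to check the Néron property étale locally, so let $(T,\tau)$ be a pointed family over an étale $S'\to S$. Surjectivity follows from (b) and the formula $y=(y-y\tau)+y\tau$.

For injectivity, represent a section locally by $(h,a)\in H(T)\times G(S'_K)$, and suppose $h+a=0$ on $T_K$. Then $a=-h\tau\in H(S')$. So the section is also represented by $(h-h\tau,0)$, which vanishes by (a). ∎

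**Proof of Theorem C.** Condition (a) follows from separatedness. Condition (b) is a pointed mapping property of the kind proved in [KW]. We deduce it from Proposition 3.1.

Replace $S$ by the étale $S$-scheme in question, which we may take affine and connected. Let $s\in S$, let $z=\tau(s)$, and let $Y\subset H$ be an affine neighbourhood of $0(s)$. Take a valuation ring $W$ of $K(T)$ dominating $\mathcal O_{T,z}$, and put $O=W\cap K$.

By Proposition 3.1, $y$ extends over $T_O$. The map $\operatorname{Spec}W\to T_O$ sends the closed point to the closed point of the section $\tau$. Its composite with $y$ therefore lands in $Y$, so $y^*\mathcal O(Y)\subset W$.

The normal local domain $\mathcal O_{T,z}$ is the intersection of all such $W$. Hence $y$ is defined along $\tau$, and Lemma 2.1 gives (b). ∎

## 4. Proof of Theorem A

We algebraize the formal group to a chart, and then glue all charts. In this section, for the generic point $\mathfrak p$ of $S$, we put $N_\mathfrak p=G$.

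### 4.1. Necessity, and reduction of (2) to (1)

Suppose $N$ is a Néron stack. Étale locally on $S$, its zero section lifts to an étale atlas. The formal completion along such a lift is independent of the choices, so it descends to $S$. By smoothness, it is Zariski locally the formal spectrum of a power series ring. The restriction of $N$ to $\mathcal O_{S,\mathfrak p}$ is $N_\mathfrak p$ by uniqueness. This proves (F).

If (F) holds, the differentials $dt_i$ at the origin form a basis of every $\omega_\mathfrak p$. So they form a basis of $\omega$, which is thus locally free.

Conversely, let $S$ be a $\mathbb Q$-scheme and let $\omega_1,\dots,\omega_g$ be a local basis of $\omega$. Invariant forms on $G$ are closed. Their formal primitives $t_i=\int_0\omega_i$ lie in every $\Lambda_\mathfrak p$ and are coordinates there. So (F) holds.

A Deligne–Mumford stack with trivial stabilizers is an algebraic space, so (1) implies (2). For the rest of the section, assume (F).

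### 4.2. A formal extension lemma

The next lemma is in the spirit of Levi's extension theorem and of Faltings's work on formal meromorphic functions [Fa]. Write $t=(t_1,\dots,t_g)$.

**Lemma 4.1.** *Let $R$ be a noetherian normal domain, let $0\ne h\in R$, and let $f\in R[1/h][[t]]$. Suppose that for each height one prime $\mathfrak q\ni h$ there is $Q_\mathfrak q\in R_\mathfrak q[[t]]$ with $Q_\mathfrak q(0)\ne0$ and $Q_\mathfrak qf\in R_\mathfrak q[[t]]$. Then there is $P\in R[[t]]$ such that $Pf\in R[[t]]$ and $P(0)$ is a power of $h$.*

*Proof.* Put $B=R[[t]]$, and consider the cyclic module
$$M=B\bar f\subset (R[1/h]/R)[[t]].$$
Let $M_n$ consist of its elements of order at least $n$. Choose $a$ such that $Q_\mathfrak q(0)$ divides $h^a$ in $R_\mathfrak q$ for the finitely many $\mathfrak q\ni h$.

Suppose $b\bar f\in M_n$. Since $Q_\mathfrak qbf\in R_\mathfrak q[[t]]$, the degree $n$ coefficients of $bf$ lie in $Q_\mathfrak q(0)^{-1}R_\mathfrak q$. By normality, they lie in $h^{-a}R$. Therefore
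$$h^aM_n\subset M_{n+1},\qquad \operatorname{gr}M\subset(h^{-a}R/R)[t].$$

In particular, $\operatorname{gr}M$ is a finitely generated $R[t]$-module. Choose homogeneous generators, of degrees at most $d$, and lift them to $m_1,\dots,m_r\in M$. The ring $B$ is $(t)$-adically complete and $\bigcap M_n=0$. So successive approximation writes every element of $M_{d+1}$ as $\sum b_im_i$ with $b_i\in(t)$.

Thus $h^{a(d+1)}\bar f=b\bar f$ for some $b\in(t)$. Take $P=h^{a(d+1)}-b$. ∎

### 4.3. Existence of a chart

Let $T$ be smooth over $S$ and let $y\in G(T_K)$. For each $\mathfrak p$ of codimension at most one, $y$ extends to
$$y_\mathfrak p:T\times_S\operatorname{Spec}\mathcal O_{S,\mathfrak p}\to N_\mathfrak p .$$
The scheme $T$ is normal, and its codimension one points lie over such $\mathfrak p$. Pulling back invariant forms therefore gives a map
$$y^*:\omega\otimes\mathcal O_T\to\Omega^1_{T/S}.$$

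A **chart** is an affine scheme $X$, smooth over $S$, together with $x\in G(X_K)$ such that $x^*$ is an isomorphism. For a chart, every $x_\mathfrak p$ is étale.

**Lemma 4.2.** *Zariski locally on $S$, there is a chart $(X,x)$ with a section $\xi$ such that $x\xi=0$.*

*Proof.* Assume $S=\operatorname{Spec}R$, with coordinates $t$ as in (F), and that $R$ is not a field. Put $B=R[[t]]$.

*Step 1: bounding denominators.* Over a dense open subset of $S$, the group $G$ extends to a semi-abelian scheme. By Theorem C this gives the identity component of $N_\mathfrak q$ for almost all $\mathfrak q$. So each $f\in\mathcal O_{G,0}$ lies in $\Lambda_\mathfrak q$ for almost all $\mathfrak q$. Moreover, for every $\mathfrak q$, the function $f$ is a quotient of two functions on an affine neighbourhood of the zero section of $N_\mathfrak q$, with denominator nonzero at $0\in G$.

Fix a height one prime $\mathfrak p$. Choose generators $f_i$ of the ring of an affine neighbourhood of the zero section of $N_\mathfrak p$. By the preceding paragraph, $f_i\in R[1/h][[t]]$ for some $h\notin\mathfrak p$, and Lemma 4.1 applies. We get $P\in B$ with $P(0)\notin\mathfrak p$ and all $f_i\in B[1/P]$. So the tautological map $\operatorname{Spec}K[[t]]\to G$ factors through $\operatorname{Spec}(B\otimes_RK)[1/P]$.

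Varying $\mathfrak p$, we find $P_1,\dots,P_r$ whose constant terms have no common zero in codimension at most one. The factorizations agree generically, so they glue to a morphism
$$\textstyle\bigcup_jD(P_j)\to G,\qquad \bigcup_jD(P_j)\subset\operatorname{Spec}(B\otimes_RK).$$

*Step 2: algebraizing.* By Popescu's theorem, the elements $t_i$ and $P_j$ and this morphism descend to a smooth $R$-algebra $C$ with a map $C\to B$. Let $\xi$ be the section given by $C\to B\to R$, and let $J$ be its ideal.

The map $J/J^2\to(t)/(t)^2$ is a surjection of finite projective modules. After localizing $R$, choose elements of $J$ lifting a basis of its kernel. Their zero scheme is smooth along $\xi$. Let $X$ be a smooth connected affine neighbourhood of $\xi$ in it.

The first infinitesimal neighbourhood of $\xi$ in $X$ is $\operatorname{Spec}B/(t)^2$. We obtain a rational map $x:X_K\dashrightarrow G$, defined wherever some $P_j$ is nonzero. It satisfies $x\xi=0$ and identifies $\omega$ with $\xi^*\Omega^1_{X/R}$.

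*Step 3: removing poles.* By Weil's theorem over $K$, the locus where $x$ is undefined has pure codimension one. Let $Y$ be a component of its closure in $X$. Every $P_j$ vanishes on $Y$, so $\xi^{-1}(Y)$ has codimension at least two.

Suppose $\xi^{-1}(Y)$ has a generic point $s$. The section $\xi$ is locally defined by $g$ equations. Krull's height theorem and catenarity give
$$\dim\mathcal O_{S,s}+g-1=\dim\mathcal O_{Y,\xi(s)}\le g,$$
a contradiction. So we can shrink $X$ around $\xi$ until $x$ is defined on all of $X_K$. Shrinking once more makes $x^*$ an isomorphism. ∎

### 4.4. Fibre products of charts

Let $U$ be the disjoint union of representatives of all charts, and write $x\in G(U_K)$ for the resulting point. Let $T$ be smooth over $S$ and let $y\in G(T_K)$. Let $Z_y$ be the étale $T$-space representing the sheaf
$$T'\longmapsto\{u\in\operatorname{Hom}_S(T',U): xu=y\text{ on }T'_K\}$$
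on the small étale site of $T$. It has a tautological map to $U$.

We record a uniqueness property of these lifts.

> $(*)$ Let $W$ be a connected smooth $S$-scheme. Two maps $u_1,u_2:W\to U$ with $xu_1=xu_2$ are equal if their equalizer meets $W_K$.

Indeed, $U_K\to G$ is étale and separated, so the equalizer is open and closed in $W_K$. The scheme $W_K$ is connected and is schematically dense in $W$.

**Lemma 4.3.** *For every smooth $S$-scheme $V$, the map*
$$Z_y(V)\to\{(a,b)\in U(V)\times T(V): xa=yb\text{ on }V_K\}$$
*is bijective.*

*Proof. Injectivity.* Two points with the same image are given locally by one map $V\to T'$, with $T'$ étale over $T$, and two lifts $T'\to U$ that agree on $V$. By $(*)$, the lifts agree on every component of $T'$ meeting the image of $V$.

*Surjectivity.* By injectivity, the question is étale local on $V$. Assume that $S$ and $T$ are affine, that $V=\operatorname{Spec}R'$ is connected, and that $a$ factors through a chart $X$. Shrinking $V$, write the completion of $T\times_SV$ along the graph of $b$ as $R'[[s]]$, where $s=(s_1,\dots,s_n)$.

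Let $\mathfrak q\subset R'$ have height at most one. It lies over a point $\mathfrak p$ of codimension at most one. Since $x_\mathfrak p$ is étale, $a$ extends uniquely to a formal lift of $y_\mathfrak p$, given by a homomorphism
$$\mathcal O(X)\to R'_\mathfrak q[[s]].$$
By uniqueness, each of these agrees with the one for $\mathfrak q=0$. Since $R'$ is normal, they define a homomorphism $\hat u:\mathcal O(X)\to R'[[s]]$.

The equality $x\hat u=y$ holds over $\operatorname{Frac}(R')[[s]]$. As $G$ is separated, it holds over the subring $R'[[s]]\otimes K$.

The map $\mathcal O(T)\to R'[[s]]$ is regular. Popescu's theorem therefore gives a smooth $T$-scheme $W$, a lift $w:V\to W$ of $b$, and a map $u:W\to X$, such that $uw=a$ and $xu=y$.

Localizing étale on $W$, and hence on $V$, assume that $q:W\to T'$ is a pointed family with section $\sigma$, where $T'$ is connected and étale over $T$. The maps $u$ and $u\sigma q$ both lift $y$ and agree along $\sigma$. They are equal by $(*)$. Thus $u\sigma$ defines a map $T'\to Z_y$, and its composite with $qw$ maps to $(a,b)$. ∎

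**Lemma 4.4.** *Every $y\in G(T_K)$, with $T$ smooth over $S$, lifts to $U$ étale locally on $T$.*

*Proof.* We use Weil's difference trick. Shrink $S$ so that Lemma 4.2 applies. On $T\times_ST$ put $d=y\,\mathrm{pr}_1-y\,\mathrm{pr}_2$. Apply Lemma 4.3 with $V=T$, with $b$ the diagonal, and with $a$ induced by $\xi$. It shows that the open image $\Omega$ of $Z_d\to T\times_ST$ contains the diagonal.

Let $\bar z$ be a geometric point of $T$ over $s\in S$. The fibre of $\Omega$ over $\bar z$ is a nonempty open subset of the geometric fibre of $T$. It therefore contains a point that is separable algebraic over $\kappa(s)$. Lift this point to $\sigma:S'\to T$, with $S'$ an affine étale neighbourhood of $s$.

Pulling back $Z_d$ along $\mathrm{id}\times\sigma$ shows that $y-y\sigma$ lifts to a chart $(X,x)$ on an étale neighbourhood of $\bar z$. Then $y$ lifts to the chart $(X\times_SS',\,x+y\sigma)$. ∎

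### 4.5. The Néron stack

Take $T=U$ and $y=x$, and put $Z=Z_x$. By Lemma 4.3,
$$Z(V)=U(V)\times_{G(V_K)}U(V)$$
for smooth $S$-schemes $V$, and hence for smooth $S$-spaces.

Apply Yoneda's lemma in the category of smooth $S$-spaces. First, exchanging the two factors defines an involution of $Z$, so both projections $Z\to U$ are étale. The iterated fibre products of $Z$ over $U$ are then smooth, and Yoneda's lemma makes $Z\rightrightarrows U$ an étale groupoid. Put
$$N=[U/Z].$$

This is a smooth Deligne–Mumford stack, and $x$ induces a map $N_K\to G$. For smooth $V$, the functor $N(V)\to G(V_K)$ is fully faithful by Lemma 4.3 and locally essentially surjective by Lemma 4.4. So it is an equivalence.

Every smooth affine $K$-scheme spreads out to a smooth $S$-scheme. Passing to the limit shows that $N_K\to G$ is an equivalence on smooth $K$-schemes. Both sides are smooth, so it is an isomorphism. Thus $N$ is a Néron stack.

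### 4.6. Stabilizers

Let $B$ be the strict henselization of a chart $X$ at a geometric point, and let $k$ be its residue field. By the definition of $Z$, the stabilizer of that point is the group of $S$-automorphisms $\varphi$ of $B$ that act trivially on $k$ and preserve $x$. This group is finite, because such a $\varphi$ is determined by a point in one fibre of the quasi-finite map $X_K\to G$.

Suppose $\varphi^\ell=1$, where $\ell$ is a prime invertible in $k$. Then $B$ decomposes into eigenspaces for $\varphi$. The action on $\Omega^1_{B/S}\otimes k$ is trivial, since $\varphi$ fixes the basis pulled back from $\omega$. So an eigenvector with eigenvalue different from $1$ has differential zero in $\Omega^1_{B/S}\otimes k$.

Consequently there are invariant elements $b_1,\dots,b_g\in B$ whose differentials form a basis. They identify $B$ with a strict henselization of $\mathbb A^g_S$. Since $\varphi$ fixes them and acts trivially on $k$, it is the identity. This proves the assertion on stabilizers and completes the proof of Theorem A. ∎

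## 5. Applications

We use Edixhoven's theorem [Ed]: for a tame Galois extension of discrete valuation rings, the Néron model of an abelian variety is the fixed locus in the Weil restriction of the Néron model upstairs. In particular, its Lie algebra is the module of Galois invariants in the Lie algebra upstairs.

**Proof of Corollary B.**

(1) Reflexive sheaves on regular schemes of dimension at most two are locally free. This gives the first assertion.

For the converse, let $f:S'\to S$ be a finite normal cover with function field $K'$. Take $G=\operatorname{Res}_{K'/K}E_{K'}$, where $E$ is a complex elliptic curve. Classical Néron models commute with Weil restriction [BLR, 7.6/6], so $\omega^\vee\cong f_*\mathcal O_{S'}$. The hypothesis therefore forces every such $f$ to be flat. By Zariski's main theorem, every finite normal cover of an affine étale $S$-scheme is then flat too.

Suppose $n=\dim S\ge3$. The product of $\mathbb A^{n-3}$ with a normal cone over an abelian surface is not Cohen–Macaulay. Noether normalization makes it a non-flat finite cover of $\mathbb A^n$. Pulling it back along étale coordinates at a smooth point of $S$ gives a contradiction.

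Suppose $S$ is a singular surface. The local étale fundamental group at a singular point is nontrivial, by the theorem of Mumford and Flenner [Fl]. So some étale neighbourhood has a finite normal cover that is étale in codimension one but not étale. This cover is not flat, since otherwise its discriminant would be a unit. This is again a contradiction.

(2) Local freeness can be checked étale locally, so let the divisor be $x_1\cdots x_r=0$. For suitable $n$, the abelian variety has semi-abelian reduction in codimension one on the regular Kummer cover
$$f:S'=S[x_1^{1/n},\dots,x_r^{1/n}]\to S.$$
In characteristic zero, it then extends to a semi-abelian scheme $H$ over $S'$ [FC, V.6.7]. Edixhoven's theorem and reflexivity give $\omega^\vee=(f_*\operatorname{Lie}H)^{\mu_n^r}$. This is a direct summand of a vector bundle, so it is locally free.

(3) Write $f:X\to S$ for the fibration. We claim that for $G=\operatorname{Pic}^0(X_K)$, the sheaf $\omega^\vee$ agrees with $R^1f_*\mathcal O_X$ in codimension one.

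Work over the local ring of a codimension one point. Blowing up, we may assume that the special fibre has normal crossings. This does not change $H^1(X,\mathcal O)$. After adjoining a suitable $n$-th root of a uniformizer, the normalized base change $X'$ has rational singularities and a semistable resolution $X''$ [KKMS].

The relative $\operatorname{Pic}^0$ of $X''$ is a semi-abelian scheme with Lie algebra $H^1(X'',\mathcal O)=H^1(X',\mathcal O)$. The $\mu_n$-invariants of this module are $H^1(X,\mathcal O)$. Edixhoven's theorem proves the claim.

For a Lagrangian fibration, $R^1f_*\mathcal O_X\cong\Omega^1_S$. This is Matsushita's theorem [Ma]; see [Sch] for non-compact $X$. So $\omega$ is locally free. Finally, $\operatorname{Aut}^0(X_K)$ is isogenous to $G$, and over a $\mathbb Q$-scheme an isogeny induces an isomorphism of Hodge sheaves. ∎

**Example 5.1 (stacks are necessary).** Let $k$ be algebraically closed of characteristic $p$. Choose an elliptic curve $E_a$ over $k[[a]]$ with supersingular closed fibre and a section $P_a$ of exact order $p$. Such a curve is obtained by finite base change from a generically ordinary family. Take a second copy $(E_b,P_b)$ over $k[[b]]$.

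Over $S=\operatorname{Spec}k[[a,b]]$, put $B=E_a\times E_b$, $\gamma=(P_a,P_b)$ and $G=B_K/\langle\gamma\rangle$. The section $\gamma$ vanishes exactly at the closed point. So $B\to N_\mathfrak p$ is an étale isogeny over every codimension one point, and (F) holds.

Suppose the Néron stack $N$ were an algebraic space. The map $B\to N$ is étale, since it is étale in codimension one. The sections $0$ and $\gamma$ have the same image and agree at the closed point, so they would be equal. Thus $G$ has a Néron stack over a regular surface, but no Néron model.

## 6. Proof of Theorem D

We use two results of Alper, Halpern-Leistner, Hall and Rydh [AHHR, Theorems 1.2 and 1.8], in the case of quasi-separated algebraic spaces.

* Every affine closed subscheme has an affine étale neighbourhood.
* The pushout of a closed immersion along an affine morphism exists. Étale locally it is the spectrum of the fibre product of rings, and such spectra are pushouts among quasi-separated algebraic spaces.

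### 6.1. Sufficiency

Let $H$ be as in the theorem. All its fibres are wound, by Proposition 3.1(2). The local rings of an étale $O_\mathfrak p$-scheme are valuation rings, and the residue extensions are separable. Applying Proposition 3.1(1) over these local rings shows that $H$ satisfies (a) and (b) of Proposition 3.2 over $O_\mathfrak p$. This settles case (I).

In case (II), the group $H_\kappa$ has a classical Néron model over $D$, by [BLR, 10.2/2]. Let $\overline H$ be its identity component. Form the pushout
$$H'=H\amalg_{H_\kappa}\overline H\qquad\text{over}\qquad O=O[1/\pi]\times_\kappa D .$$
Patching smooth algebras over such a fibre product of rings gives a smooth algebra with the prescribed restrictions [St, *More on Algebra*, "Fibre products of rings, III"]. So $H'$ is smooth over $O$.

Every flat affine $O$-scheme is the pushout of its own restrictions. Hence, for flat $T$,
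$$H'(T)=H(T[1/\pi])\times_{H(T_\kappa)}\overline H(T_D).$$
This formula makes $H'$ a commutative group and proves (a).

For (b), first extend $y$ to $T[1/\pi]\to H$. Its restriction to $T_\kappa$ extends to a map from $T_D$ to the classical Néron model. That map lands in $\overline H$, because the fibres of $T$ are connected and $y\tau=0$. Now apply Proposition 3.2.

### 6.2. The structure of a Néron model

Let $N$ be a Néron model of $G$ over $O$.

**Lemma 6.1.** *$N$ is separated, and $N^0$ is a finitely presented scheme.*

*Proof.* Let $E\subset N$ be the schematic closure of $0\in G$. It is a flat closed subgroup, and it is locally finitely presented by Raynaud–Gruson. So $N/E$ is a smooth separated algebraic space with generic fibre $G$. The Néron property gives a left inverse to $N\to N/E$. Thus $E$ is trivial and $N$ is separated.

Étale locally on $O$, choose a pointed family $V$ with an étale map to $N$ taking the section to $0$. The image of the addition map $V\times V\to N$ is $N^0$. So $N^0$ is open and quasi-compact.

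Noetherian approximation and Chow's lemma [Kn, IV.3.1] give a proper birational map $Y\to N^0$, with $Y$ an integral scheme. It is finitely presented by Raynaud–Gruson.

The strict local ring of $N^0$ at the generic point of its closed fibre is a valuation ring. Over that ring, $Y\to N^0$ has a section by properness, and the generic fibre is schematically dense. So the map is an isomorphism there, and hence over an open neighbourhood.

Thus $N^0$ has a fibrewise dense open subspace that is a scheme. This subspace carries a birational group law. By the Weil–Artin theorem [BLR, 6.6/1], such a law comes from a smooth separated group scheme. A birational group law determines its group, so this group scheme is $N^0$. ∎

### 6.3. A lifting lemma

The second half of the next proof is Gabber's observation that henselization depends only on the ideal.

**Lemma 6.2.** *Let $A_0\subset A$ be $O$-algebras with a common ideal $I$. Let $H$ be a smooth separated $O$-scheme, and let $\bar y\in H(A/I)$. There is an étale $A_0$-algebra $B_0$, with $B_0/IB_0=A_0/I$, such that $\bar y$ lifts to $H(B_0\otimes_{A_0}A)$.*

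*Proof.* The graph of $\bar y$ has an affine étale neighbourhood in $H\times_O\operatorname{Spec}A$. This neighbourhood is smooth over $A$. By the lifting theorem for smooth algebras [St, Tag 07M7], $\bar y$ lifts over an étale $A$-algebra $B$ with $B/IB=A/I$.

Write $B=A[z_1,\dots,z_n]/J$, with each $z_i$ mapping into $IB$. Choose $f_i\in J$ with $f_i\equiv z_i$ modulo $I[z]$. Then $f_i\in A_0[z]$, and the Jacobian determinant $\Delta$ of the $f_i$ is congruent to $1$. So
$$B_1=\bigl(A_0[z]/(f_1,\dots,f_n)\bigr)[1/\Delta]$$
is étale over $A_0$, with $B_1/IB_1=A_0/I$.

The map $B_1\otimes_{A_0} A\to B[1/\Delta]$ is a surjection of étale $A$-algebras and an isomorphism modulo $I$. Its kernel is therefore generated by an idempotent $c\in I(B_1\otimes_{A_0} A)=IB_1$. Take $B_0=B_1[1/(1-c)]$. ∎

### 6.4. Necessity

Put $H=N^0$. By Lemma 6.1, it remains to show that $H_{\widehat\kappa}$ is wound.

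*Case (I).* Suppose $\iota:\mathbb G_a\hookrightarrow H_\kappa$. Apply Lemma 6.2 with
$$A=O[s],\qquad I=\mathfrak m[s],\qquad A_0=O+I .$$
We obtain a lift $y:T'=\operatorname{Spec}(B_0\otimes_{A_0} A)\to H$ of $\iota$. Here $T'$ is smooth over $O$, with closed fibre $\mathbb A^1_\kappa$.

Since $\mathfrak m=\mathfrak m^2$, we have the filtered union
$$A_0=\bigcup_{0\ne\varepsilon\in\mathfrak m}O[\varepsilon s].$$
So $B_0$ descends to an étale $O[\varepsilon s]$-algebra for some $\varepsilon$. Let $T$ be its spectrum. Then $T$ is smooth over $O$, and $T'\to T$ is an isomorphism on generic fibres.

By the Néron property, $y:T'\to N$ factors through $T$. But $T'_\kappa=\mathbb A^1_\kappa$ maps into the finite fibre of $T$ over $\varepsilon s=0$. So $\iota$ is constant, a contradiction.

*Case (II).* Let $N'$ be the connected component of $N_D$ containing the zero section. Since $N_D$ is normal, $N'$ is an open and closed subgroup with generic fibre $H_\kappa$. It is a scheme, by Anantharaman's theorem on separated group spaces over one-dimensional bases [An, 4.B]. We show that $N'$ is a Néron model of $H_\kappa$.

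Let $\overline T$ be smooth over $D$, and let $\bar y:\overline T_\kappa\to H_\kappa$. Extensions of $\bar y$ are unique by separatedness, so we may work locally on $\overline T$. Lift $\overline T$ to a smooth affine $O$-scheme $\operatorname{Spec}A_0$. Since $\pi\mathfrak p=\mathfrak p$, the ideal $I=\mathfrak pA_0$ is also an ideal of $A=A_0[1/\pi]$.

Lemma 6.2 lifts $\bar y$ to $\operatorname{Spec}B_0[1/\pi]\to H$, where $B_0$ is smooth over $O$ and $\operatorname{Spec}(B_0/\mathfrak pB_0)=\overline T$. The Néron property extends this lift to $\operatorname{Spec}B_0\to N$. Reducing modulo $\mathfrak p$ gives the required map $\overline T\to N'$.

So $H_\kappa$ has a Néron model over $D$. By [BLR, 10.2/2], $H_{\widehat\kappa}$ is wound.

*Perfect $\kappa$.* In this case, Chevalley's theorem shows that $H_{\widehat\kappa}$ is wound exactly when $H_\kappa$ is semi-abelian. If so, apply Proposition 3.1(2) after extending $O_\mathfrak p$ to a valuation ring of $\overline K$. It shows that all fibres of $H$ over $O_\mathfrak p$ are semi-abelian. This completes the proof of Theorem D. ∎
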